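\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\Dc}{\overline{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\zb}{\overline{z}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\B}{\mathcal{B}}
\title[The Gleason problem]{On the Gleason problem on weakly
pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We solve the Gleason problem for $A(\D)$ and $H^{\infty}(\D)$ on every smooth
bounded pseudoconvex domain in $\C^2$, and on every bounded pseudoconvex domain
with real analytic boundary in $\C^n$.
\end{abstract}
\maketitle

For a bounded domain $\D$ in $\C^n$, $n\geq 2$, let $H^{\infty}(\D)$ be the
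algebra of bounded holomorphic functions on $\D$. We write $A(\D)$ and
$A^{\infty}(\D)$ for the subalgebras of functions that are continuous,
respectively $C^{\infty}$-smooth, on $\Dc$. Throughout, $\B$ stands for either
$A(\D)$ or $H^{\infty}(\D)$. If $\D$ is pseudoconvex, then a holomorphic function
$f$ that vanishes at $p\in\D$ can be written as
\begin{equation}\label{EqnGleason}
f=(z_1-p_1)g_1+\cdots+(z_n-p_n)g_n
\end{equation}
with $g_1,\ldots,g_n$ holomorphic on $\D$. Our subject is the following question.
\begin{quote}
\textit{Let $\D$ be a smooth bounded pseudoconvex domain, and let $f\in\B$ vanish
at $p\in\D$. Can the functions $g_j$ in \eqref{EqnGleason} be chosen in $\B$?}
\end{quote}
This is the Gleason problem, posed for the ball algebra in \cite{Gleason64}.

Leibenzon gave a positive answer on convex domains with $C^2$ boundary (see
\cite{Henkin71}), and the strongly pseudoconvex case was settled in
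\cite{Henkin71,KerzmanNagel71,Ovrelid71}. The results closest to ours concern
$A(\D)$ on weakly pseudoconvex domains in $\C^2$. Beatrous \cite{Beatrous80}
solved the problem when some complex line through $p$ meets the boundary only at
strongly pseudoconvex points. Forn{\ae}ss and {\O}vrelid \cite{FornaessOvrelid83}
solved it when the boundary is real analytic, and Noell \cite{Noell85} when it is
of finite type. Reinhardt domains in $\C^2$ are treated in
\cite{BacklundFallstrom95,LemmersWiegerinck01}. Without boundary regularity the
answer can be negative \cite{BacklundFallstrom98}. As far as we know, the problem
has remained open for general smooth pseudoconvex domains in $\C^2$, and for real
analytic ones in $\C^n$ with $n\geq 3$.

\begin{remark}
The usual route to \eqref{EqnGleason} is through sup-norm estimates for $\dbar$ or
$\dbar_b$. These are not available here. There are smooth bounded pseudoconvex
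domains in $\C^2$ on which such estimates fail, and even ones on which the corona
theorem fails \cite{Berndtsson93,FornaessSibony93}.
\end{remark}

Our main result answers the question completely in dimension two.

\begin{theorem}\label{Thm1}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^2$ and $p\in\D$. Then every
$f\in\B$ with $f(p)=0$ has the form $(z_1-p_1)g_1+(z_2-p_2)g_2$ with
$g_1,g_2\in\B$.
\end{theorem}

In higher dimensions we use Kohn's multiplier ideals \cite{Kohn79}. Let $\rho$ be a
defining function and $q\in b\D$. In the ring of germs of smooth functions at $q$,
put $I_0=(\rho)$. Let $I_k'$ be the ideal generated by $I_k$ and the coefficients of
the forms
\begin{equation}\label{EqnKohn}
\partial\psi_1\wedge\cdots\wedge\partial\psi_j\wedge\partial\rho\wedge\dbar\rho
\wedge(\partial\dbar\rho)^{n-1-j},\qquad \psi_i\in I_k,\quad 0\leq j\leq n-1,
\end{equation}
and let $I_{k+1}$ consist of the germs $g$ such that $|g|^m\leq|\psi|$ for some
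$m\geq1$ and $\psi\in I_k'$. These ideals do not depend on the choice of $\rho$. The
point $q$ is of \textit{finite ideal type} if $1\in I_k$ for some $k$. By the
theorems of Kohn \cite[Section 6]{Kohn79} and of Diederich and Forn{\ae}ss
\cite{DiederichFornaess78}, this holds at every boundary point of a bounded
pseudoconvex domain with real analytic boundary.

\begin{theorem}\label{Thm2}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$ whose boundary is real
analytic or, more generally, of finite ideal type at every point. Then every
$f\in\B$ that vanishes at $p\in\D$ has the form \eqref{EqnGleason} with
$g_1,\ldots,g_n\in\B$.
\end{theorem}

In both cases it follows that evaluation at $p$ is the only character of
$H^{\infty}(\D)$ that sends each $z_j$ to $p_j$. We do not settle the problem for
arbitrary smooth pseudoconvex domains in dimension $n\geq3$.

The proof of Theorem \ref{Thm1} has parallels with the scheme used by \c{S}ahuto\u{g}lu and
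Zeytuncu \cite{SahutogluZeytuncu17} for Hankel operators on Hartogs domains
$\{|w|<e^{-\varphi(z)}\}$, which builds on \cite{FuStraube02,ChristFu05}. They
consider the $\dbar$-equation only for a holomorphic function times a fixed smooth
form. They gain a factor $1/k$ on the mode $w^k$, and pass by duality to lower bounds
for Schr\"odinger operators with magnetic field $k\Delta\varphi$. The Gleason problem
leads to data of the same kind. Here no symmetry is assumed, and the duality runs in the
opposite direction. Integration along the normal is analogous to division by $k$ (Lemma
\ref{LemPrimitive}), and an inequality weighted by the Levi form is analogous to the
Schr\"odinger estimate (Lemma \ref{LemLevi}). By duality the fixed form can then be
taken divisible by a high power of the Levi form (Lemma \ref{LemDensity}). The aim of
moving the data off the weakly pseudoconvex points goes back to
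\cite{Beatrous80,FornaessOvrelid83}.

We begin with notation and several lemmas. From now on $\D$ is smooth, bounded and
pseudoconvex, $p=0$, and $\rho\in C^{\infty}(\C^n)$ is a defining function that equals
the signed distance near $b\D$. We write $\rho_j=\partial\rho/\partial z_j$.

Given $q\in b\D$, make a special unitary change of coordinates so that the outer unit
normal at $q$ is $\nu=(0,\ldots,0,1)$. For $z$ near $q$ and $1\leq i\leq n-1$ put
\[\gamma_i(z)=\frac{\rho_i(z)}{\rho_n(z)},\qquad
X_{z,i}=\partial_i-\gamma_i(z)\partial_n.\]
We regard $X_{z,i}$ as a vector field with \textit{constant} coefficients, in which
$z$ is a parameter. For $f\in H^{\infty}(\D)$ set $f_0=f$. For a multi-index
$\alpha=(\alpha_1,\ldots,\alpha_{n-1})\neq0$ set
\[f_{\alpha}(z)=\int_0^{s_0}\frac{s^{|\alpha|-1}}{(|\alpha|-1)!}
(X_z^{\alpha}f)(z-s\nu)\,ds.\]
The $i$th unit multi-index is denoted by $1_i$. Like Leibenzon's argument, the first
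lemma rests on the better Cauchy estimates in complex tangential directions.

\begin{lemma}\label{LemPrimitive}
There are $s_0>0$ and a ball $U$ centered at $q$ such that the following statements
hold for all $f\in H^{\infty}(\D)$ and all $\alpha$.
\begin{enumerate}
\item[(i)] $f_{\alpha}$ is smooth on $U\cap\D$, and each of its derivatives is
$O(|\rho|^{-N})$ for some $N$.
\item[(ii)] If $|\alpha|>2m$, then $f_{\alpha}\in C^m(U\cap\Dc)$.
\item[(iii)] If $f$ is $C^{m+1}$ up to the boundary near $q'\in U\cap b\D$, then
$f_{\alpha}$ is $C^m$ up to the boundary near $q'$.
\item[(iv)] The form $\dbar f_{\alpha}+\sum_i\alpha_if_{\alpha-1_i}\dbar\gamma_i$
extends smoothly to $U\cap\Dc$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $\alpha=0$ is clear, so let $k=|\alpha|\geq1$. Choose $U$ and $s_0\leq1$ so
that $2\operatorname{Re}\rho_n(z-s\nu)\geq1/2$ for $z\in\overline U$ and
$0\leq s\leq s_0$. Then $\rho(z-s\nu)\leq\rho(z)-s/2$, and (i) follows from the Cauchy
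estimates.

Let $z\in U\cap\Dc$, $|\zeta_i|\leq c\sqrt s$ for $i<n$, and $|\zeta_n|\leq cs$, where
$0<c\leq1$. Since $\partial\rho(z)$ annihilates the vectors $X_{z,i}$, Taylor's formula
at $z$ gives
\[\rho\Big(z-s\nu+\sum_{i<n}\zeta_iX_{z,i}+\zeta_n\nu\Big)\leq-\frac s2+C(cs+s^2).\]
This is negative for $0<s\leq s_0$ once $c$ and $s_0$ are small. The Cauchy estimates
on this polydisc yield
\begin{equation}\label{EqnCauchy}
|(\partial^{\beta}X_z^{\alpha'}f)(z-s\nu)|\leq
C_{\alpha',\beta}\,s^{-|\beta|-|\alpha'|/2}\|f\|_{\infty}.
\end{equation}

For fixed $s>0$ the function $z\mapsto(X_z^{\alpha}f)(z-s\nu)$ is smooth on
$U\cap\Dc$. A derivative in $z$ or $\zb$ either falls on $f$ or replaces a factor
$X_{z,i}$ by a smooth multiple of $\partial_n$. So the derivatives of order at most $m$
are combinations, with smooth bounded coefficients, of the expressions in
\eqref{EqnCauchy} with $|\beta|\leq m$ and $|\alpha'|\leq k$. The corresponding
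derivatives of the integrand in the definition of $f_{\alpha}$ are therefore
$O(s^{k/2-m-1})$, and dominated convergence gives (ii).

In the situation of (iii), apply the Cauchy estimates to the derivatives of $f$ of order
at most $m+1$. For $z$ near $q'$, the derivatives of $f$ of order at most $m+k$ at
$z-s\nu$ are then $O(s^{1-k})$. Hence the derivatives of the integrand of order at most
$m$ are bounded, which gives (iii).

Finally, put $G_i(z,s)=(X_z^{\alpha-1_i}f)(z-s\nu)$ when $\alpha_i\geq1$. As $f$ is
holomorphic, $\dbar$ acts only on the coefficients $\gamma_i$. Therefore
\begin{align*}
\dbar f_{\alpha}&=\sum_i\alpha_i\dbar\gamma_i\int_0^{s_0}\frac{s^{k-1}}{(k-1)!}
\frac{\partial G_i}{\partial s}\,ds
=\sum_i\alpha_i\dbar\gamma_i\left(\frac{s_0^{k-1}}{(k-1)!}G_i(\cdot,s_0)
-f_{\alpha-1_i}\right).
\end{align*}
Since $G_i(\cdot,s_0)$ is smooth on $U\cap\Dc$, this proves (iv).
\end{proof}

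In the next two lemmas $n=2$. For a smooth real function $r$ we denote by
\[\lambda_r=r_{1\bar1}|r_2|^2+r_{2\bar2}|r_1|^2
-2\operatorname{Re}(r_{1\bar2}\,r_2\,r_{\bar1})\]
the Levi form of its level sets, and we put $\lambda=\lambda_{\rho}$. By Oka's lemma
$-\log(-\rho)$ is plurisubharmonic in $\D$ near $b\D$. Hence $\lambda\geq0$ at all points
of $\Dc$ close to $b\D$.

The following inequality combines a Lelong--Jensen type identity (compare
\cite{Demailly87}) with an exponential weight as in \cite{Kohn73}. It is a quantitative
form of the fact that the Shilov boundary lies in the closure of the strongly pseudoconvex
points (see \cite{Basener77}). It is important for us that $\tau$ may be small.

\begin{lemma}\label{LemLevi}
Let $r\in C^{\infty}(\C^2)$ be real valued with $\{r\leq0\}$ compact, and let
$r(0)<-s_1<0$. Assume that $dr\neq0$ and $\lambda_r\geq0$ on $S=\{-s_1\leq r\leq0\}$. Put
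$D=\{r<0\}$. Then there is $C>0$ such that
\[|h(0)|^{\tau}\leq C\int_{bD}|h|^{\tau}\lambda_r\,d\sigma\]
for all $\tau>0$ and $h\in A^{\infty}(D)$, where $\sigma$ is surface measure.
\end{lemma}

\begin{proof}
Let $d^c=i(\dbar-\partial)$, and orient the level sets of $r$ in $S$ as boundaries of
sublevel sets. On each of them $\eta=d^cr\wedge dd^cr$ is a positive smooth multiple of
$\lambda_r\,d\sigma$. For a smooth real function $v$, a comparison of bidegrees gives
$dv\wedge\eta=dr\wedge d^cv\wedge dd^cr$, so that
\[dv\wedge\eta=dd^cv\wedge dr\wedge d^cr+d(dr\wedge d^cv\wedge d^cr).\]
The form $dr$ pulls back to zero on $bS$. Hence Stokes' theorem gives
\begin{equation}\label{EqnJensen}
\int_{\{r=0\}}v\eta-\int_{\{r=-s_1\}}v\eta
=\int_S\big(dd^cv\wedge dr\wedge d^cr+v\,(dd^cr)^2\big).
\end{equation}
Since $dr\neq0$ on $S$, we can fix $t>0$ such that
\[t\,dd^c|z|^2\wedge dr\wedge d^cr+(dd^cr)^2\geq dV\quad\text{on }S.\]
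Take $v=(|h|^2+\ep)^{\tau/2}e^{t|z|^2}$. Then
$dd^cv\geq v\,dd^c\log v\geq tv\,dd^c|z|^2$, so the right hand side of \eqref{EqnJensen} is
at least $\int_Sv\,dV$. The integral over $\{r=-s_1\}$ is nonnegative. Letting $\ep\to0$ we
obtain
\[\int_S|h|^{\tau}dV\leq C\int_{bD}|h|^{\tau}\lambda_r\,d\sigma.\]
By the maximum principle, $|h(0)|\leq|h(z)|$ for some $z$ with $r(z)=-s_1/2$. The proof is
completed by the sub-mean value inequality for $|h|^{\tau}$ on a ball in $S$ of fixed radius
centered at $z$.
\end{proof}

\begin{remark}
We indicate how these two lemmas relate to the Hartogs case; this is not used in the proofs.
Let $f=g(z)w^k$ on $\{|w|<e^{-\varphi(z)}\}$. The complex tangential derivative of $f$ on the
boundary is $(g'-2k\varphi_zg)w^k$. Lemma \ref{LemPrimitive}(iv) corresponds to the fact that
the commutator of $\partial_z-2k\varphi_z$ and $\partial_{\zb}$ is the magnetic field
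$2k\varphi_{z\zb}$. The boundary modulus $v=|g|^{\tau}e^{-\tau k\varphi}$ satisfies
$-\Delta v\leq\tau k(\Delta\varphi)v$, and Lemma \ref{LemLevi} is an integrated form of this
Schr\"odinger inequality.
\end{remark}

The vector field
\[\Lb=\rho_{\bar2}\frac{\partial}{\partial\zb_1}-\rho_{\bar1}\frac{\partial}{\partial\zb_2}\]
is tangent to the level sets of $\rho$. There is a smooth nowhere vanishing $3$-form $\mu$ on
$b\D$ such that $\omega\wedge dz_1\wedge dz_2$ pulls back to $\omega(\Lb)\mu$ for every
$(0,1)$-form $\omega$. Stokes' theorem gives $\int_{b\D}(\Lb u)\mu=0$ for smooth $u$, so the
transpose of $\Lb$ with respect to $\mu$ is $-\Lb$. Both $\Lb$ and $\lambda$ are unchanged by
special unitary changes of coordinates. In the coordinates of Lemma \ref{LemPrimitive} we have
\begin{equation}\label{EqnGamma}
\Lb\gamma_1=\frac{\rho_2\Lb\rho_1-\rho_1\Lb\rho_2}{\rho_2^2}=\frac{\lambda}{\rho_2^2}.
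\end{equation}
We write $W^s$ for the $L^2$-Sobolev space of order $s$.

\begin{lemma}\label{LemDensity}
Let $\D\subset\C^2$, and let $k$ and $m$ be positive integers. Then there is $a\in C^m(b\D)$
such that
\[h(0)=\int_{b\D}h\,\lambda^ka\,\mu\quad\text{for all }h\in A^{\infty}(\D).\]
\end{lemma}

\begin{proof}
Let $\|h\|_*$ be the norm of the functional $a\mapsto\int_{b\D}h\lambda^ka\mu$ on
$W^{m+2}(b\D)$. It is enough to prove that
\begin{equation}\label{EqnDual}
|h(0)|\leq C\|h\|_*\quad\text{for }h\in A^{\infty}(\D).
\end{equation}
Indeed, the Hahn--Banach theorem and reflexivity then give the required function $a$ in
$W^{m+2}(b\D)\subset C^m(b\D)$.

Fix $s_1>0$ so that $\rho(0)<-2s_1$, and so that on the collar $\{-2s_1\leq\rho\leq0\}$ the
function $\rho$ is the signed distance and $\lambda\geq0$. For a small $\ep>0$ let
\[r=\rho+\ep\lambda^4,\qquad D=\{r<0\}\subset\D.\]
The derivatives of $r-\rho$ of order at most two are $O(\ep\lambda^2)$ on $\Dc$. Hence, for
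small $\ep$, we have $dr\neq0$ and $\lambda/2\leq\lambda_r\leq2\lambda$ on the collar. Moreover
the collar contains $\{-s_1\leq r\leq0\}$, and $r(0)<-s_1$. So Lemma \ref{LemLevi} applies to
$r$.

We claim that if $\ep$ is small enough, then there are $N\geq1$ and $C>0$ such that
\begin{equation}\label{EqnLocal}
\lambda(z)^N|h(z)|\leq C\|h\|_*\quad\text{for }z\in bD\text{ and }h\in A^{\infty}(\D).
\end{equation}
Granting this, Lemma \ref{LemLevi} with $\tau=1/N$ gives
\[|h(0)|^{1/N}\leq C\int_{bD}(\lambda^N|h|)^{1/N}d\sigma\leq C\|h\|_*^{1/N},\]
which is \eqref{EqnDual}.

To prove \eqref{EqnLocal} we average the Cauchy formula over the analytic discs of Lewy
\cite{Lewy56}. We may assume that $\ell=\lambda(z)>0$. The distance from $z$ to $b\D$ is
$\delta=\ep\ell^4$. Let $q$ be the nearest boundary point. For small $\ep$ we have
$\ell/2\leq\lambda(q)\leq2\ell$. Take unitary affine coordinates $(x,y)$ centered at $q$ in
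which $z=(0,-\delta)$, and put $w=y+\rho_{xx}(q)x^2$. In the coordinates $(x,w)$ we still have
$z=(0,-\delta)$, and
\[\rho=\operatorname{Re}w+4\lambda(q)|x|^2+O(|x|^3+|x||w|+|w|^2)\]
uniformly in $q$. Let
\[R=\sqrt{\delta/\ell}=\sqrt{\ep}\,\ell^{3/2},\qquad
P=\{|x|\leq R,\ |w+\delta|\leq\delta/2\}.\]
On $P$ the error term is $O(\sqrt{\ep}\,\delta)$, and the distance to $q$ is
$O(\sqrt{\ep}\,\ell)$. We now fix $\ep$, independently of $z$, so small that on $P$ the error
is at most $\delta/8$ in absolute value and $\lambda\geq\ell/4$. Then on $P$
\begin{align*}
\rho&\geq-\tfrac32\delta+2\delta-\tfrac18\delta>0&&\text{if }|x|=R,\\
\rho&\leq-\tfrac12\delta+\tfrac18\delta+\tfrac18\delta<0&&\text{if }|x|\leq R/8.
\end{align*}

Fix a radial function $\theta\in C_0^{\infty}(\{|w|<1/2\})$ with integral one, and define
\[\Theta=\frac1{\delta^2}\,\theta\Big(\frac{w+\delta}{\delta}\Big)\frac{dx}x
\wedge dw\wedge d\overline w\quad\text{on }P\cap\Dc.\]
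By the first inequality, the extension of $\Theta$ by zero is smooth on $\Dc$ except along the
disc $P\cap\{x=0\}$. By the second, this disc lies in $\D$. Off the disc $h\Theta$ is closed.
Stokes' theorem, the Cauchy formula on $|x|=R/8$, and the mean value property in $w$ give
\[\Big|\int_{b\D}h\Theta\Big|=4\pi|h(z)|.\]
On $P\cap b\D$ we have $|x|\geq R/8$ and $\lambda\geq\ell/4$, while $\delta$ and $R$ are fixed
multiples of powers of $\ell$. So $\Theta$ pulls back to $\lambda^ka_z\mu$, where $a_z$ is smooth
and $\|a_z\|_{C^{m+2}(b\D)}\leq C\ell^{-N}$ with $C$ and $N$ independent of $z$. This proves
\eqref{EqnLocal}.
\end{proof}

The next two lemmas are used only for Theorem \ref{Thm2}. Let $\phi=(\phi_1,\ldots,\phi_l)$ be
smooth complex valued functions on an open set $W\subset\C^N$. We call $F\in C_0^{\infty}(W)$
\textit{$\phi$-flat} if $\dbar F$ and each of its derivatives are $O(|\phi|^K)$ for every $K$. The
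construction below is a degenerate version of almost holomorphic extension from a totally real
submanifold \cite{HormanderWermer68}.

\begin{lemma}\label{LemFlat}
Let $l\geq N$ and $J=\det(\partial\phi_i/\partial\overline x_j)_{i,j=1}^N$, where $x$ denotes the
variable in $\C^N$. If $F$ is $(\phi,J)$-flat, then there is a $\phi$-flat function $G$ that equals
$F$ outside the support of $\dbar F$.
\end{lemma}

\begin{proof}
All estimates are made on the compact support of $F$. On $\{J\neq0\}$ let $Y_1,\ldots,Y_N$ be the
$(0,1)$ vector fields with $Y_i\phi_j=\delta_{ij}$ for $i,j\leq N$. They commute, because their
brackets are of type $(0,1)$ and annihilate $\phi_1,\ldots,\phi_N$. The fields $JY_i$ extend smoothly
to $W$. So, by the hypothesis on $F$, for $\beta\neq0$ and all $m,K$ we have
\begin{equation}\label{EqnFlat}
\nabla^mY^{\beta}F=O(|J|^K)\quad\text{on }\{J\neq0,\ |\phi|\leq|J|\}.
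\end{equation}
Choose $\theta\in C^{\infty}(\mathbb R)$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.
For $k\geq1$ and $0<\ep_k\leq1$ let
\[G_k=\theta\Big(\frac{|\phi|^2}{\ep_k^2|J|^2}\Big)\sum_{|\beta|=k}
\frac{(-\phi_1)^{\beta_1}\cdots(-\phi_N)^{\beta_N}}{\beta!}Y^{\beta}F\]
where $J\neq0$, and let $G_k=0$ where $J=0$. By \eqref{EqnFlat}, $G_k$ is smooth on $W$ and all of its
derivatives are $O(|J|^K)$ for every $K$.

Where $|\phi|\leq\ep_k|J|$, a derivative of order $j$ of the cutoff factor is at most
$C_j(\ep_k|J|)^{-j}\leq C_j|\phi|^{-j}$. Hence $|\nabla^mG_k|\leq C_k|\phi|^{k-m}$ for $m<k$, with
$C_k$ independent of $\ep_k$. We can therefore choose $\ep_k$ so that $|\phi|\leq1$ on the support of
$G_k$ and
\begin{equation}\label{EqnTail}
|\nabla^mG_k|\leq2^{-k}|\phi|^{k-m-1}\quad\text{for }m<k.
\end{equation}
Then $G=F+\sum_kG_k$ is smooth and equals $F$ outside the support of $\dbar F$.

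Given $m$ and $K$, put $k=m+K+1$ and $H=F+G_1+\cdots+G_k$. By \eqref{EqnTail} we have
$\nabla^m\dbar(G-H)=O(|\phi|^K)$. Let $c=\frac12\min(\ep_1,\ldots,\ep_k)$. On the open set
$\{|\phi|<c|J|\}$ the cutoff factors in $H$ equal one, and $Y_iH$ telescopes to
\[Y_iH=\sum_{|\beta|=k}\frac{(-\phi_1)^{\beta_1}\cdots(-\phi_N)^{\beta_N}}{\beta!}Y^{\beta}Y_iF.\]
Since $\dbar H=\sum_i(Y_iH)\dbar\phi_i$, estimate \eqref{EqnFlat} gives
$\nabla^m\dbar H=O(|\phi|^K)$ on this set. On its complement $|J|\leq|\phi|/c$, so there all
derivatives of $\dbar F,G_1,\ldots,G_k$ are $O(|\phi|^K)$. Thus $G$ is $\phi$-flat.
\end{proof}

We apply this to the lift $\{(z,\gamma(z)):z\in b\D\}$ of the boundary, which Webster
\cite{Webster78} showed to be totally real where the Levi form is nondegenerate. The notation is that of
Lemma \ref{LemPrimitive}.

\begin{lemma}\label{LemCutoff}
Let $q\in b\D$ be of finite ideal type, and let $V\subset U$ be a neighborhood of $q$. Then there are
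functions $a_{\alpha}\in C_0^{\infty}(V)$ and an open neighborhood $V'$ of $q$ with the following
properties. On $V'$ we have $a_0=1$ and $a_{\alpha}=0$ for $\alpha\neq0$. For every $\alpha$ the form
\[E_{\alpha}=\dbar a_{\alpha}-\sum_ia_{\alpha+1_i}\dbar\gamma_i\]
vanishes to infinite order on $b\D$.
\end{lemma}

\begin{proof}
Note that $\gamma(q)=0$. We work near $(q,0)$ in $\C^N=\C^n_z\times\C^{n-1}_{\xi}$, starting with the
tuple
\[\phi^0=(\rho,\ \xi-\gamma(z),\ \overline{\xi-\gamma(z)}).\]
We allow two ways of enlarging a tuple $\phi$ of germs:
\begin{enumerate}
\item[(A)] adjoin a germ $g$ with $|g|^m\leq C|\phi|$ for some $m\geq1$ and $C>0$;
\item[(B)] adjoin the Jacobian determinant of $N$ members of $\phi$ with respect to
$(\zb,\overline{\xi})$.
\end{enumerate}
We claim that every element of Kohn's ideals $I_k$ can be adjoined to $\phi^0$ in finitely many such
steps. Step (A) accounts for complex conjugates, for linear combinations with smooth coefficients, and for
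the passage from $I_k'$ to $I_{k+1}$. It remains to treat the coefficients of \eqref{EqnKohn} once
$\overline{\psi}_1,\ldots,\overline{\psi}_j$ have been adjoined. Since
$\partial\rho=\rho_n(dz_n+\sum_i\gamma_idz_i)$, we have
\[\dbar\partial\rho\equiv\rho_n\sum_i\dbar\gamma_i\wedge dz_i\quad\text{modulo }\partial\rho.\]
So the conjugates of these coefficients are smooth linear combinations of the Jacobians, with respect to
$\zb$, of the $n$-tuples
\[(\overline{\psi}_1,\ldots,\overline{\psi}_j,\rho,\gamma_{i_1},\ldots,\gamma_{i_{n-1-j}}).\]
In such a tuple replace each $\gamma_i$ by $\xi_i-\gamma_i$, and append the $n-1$ functions
$\overline{\xi-\gamma}$. The resulting Jacobian matrix with respect to $(\zb,\overline{\xi})$ is block
triangular and has the same determinant up to sign. Hence step (B) applies, and the claim follows by
induction on $k$.

By hypothesis, finitely many steps lead to a tuple that contains $1$. Choose a neighborhood
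$W\subset V\times\C^{n-1}$ of $(q,0)$ on which all the functions involved are defined and all the
inequalities hold. Any $F\in C_0^{\infty}(W)$ is flat for the last tuple; we take one that equals $1$ near
$(q,0)$. Now undo the steps in reverse order. A step of type (A) does not change the notion of flatness. A
step of type (B) is undone by Lemma \ref{LemFlat}, which does not change $F$ near $(q,0)$. We end with a
$\phi^0$-flat function $F\in C_0^{\infty}(W)$ that equals $1$ near $(q,0)$.

Put $a_{\alpha}(z)=(\partial_{\xi}^{\alpha}F)(z,\gamma(z))$. By the chain rule, $E_{\alpha}$ is a smooth
combination of derivatives of coefficients of $\dbar F$ at $(z,\gamma(z))$. At this point
$|\phi^0|=|\rho(z)|$, so $E_{\alpha}$ vanishes to infinite order on $b\D$.
\end{proof}

The last lemma collects three known results.

\begin{lemma}\label{LemKnown}
Let $\D$ be a smooth bounded pseudoconvex domain in $\C^n$, $n\geq2$, and let $s\geq0$ be an integer.
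\begin{enumerate}
\item[(a)] \textup{(Kohn \cite{Kohn73})} Let $j\geq1$. Every $\dbar$-closed $(0,j)$-form with coefficients
in $W^s(\D)$ equals $\dbar v$ for a form $v$ with coefficients in $W^s(\D)$.
\item[(b)] \textup{(Boas and Shaw \cite{BoasShaw86}; see also \cite[Chapter 9]{ChenShawBook})} Let $n=2$.
If $E\in W^s(b\D)$ and $\int_{b\D}hE\mu=0$ for all $h\in A^{\infty}(\D)$, then $E=\Lb u$ for some
$u\in W^s(b\D)$.
\item[(c)] \textup{(Fatou and Hartogs--Bochner theorems; see \cite[Chapter 2]{KytmanovBook})} Taking
nontangential limits almost everywhere identifies $H^{\infty}(\D)$ with the space of functions in
$L^{\infty}(b\D)$ that are CR in the sense of distributions. Under this identification $A(\D)$ corresponds
to the continuous CR functions.
\end{enumerate}
\end{lemma}

Part (c) requires $b\D$ to be connected, which holds because $\D$ is pseudoconvex and $n\geq2$. We now turn
to the theorems.

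\begin{proof}[Proof of Theorem \ref{Thm1}]
Let $f\in\B$ with $f(0)=0$. We identify $f$ with its boundary values, and equations on $b\D$ are understood
in the sense of distributions. Let
\[\omega=\frac{\zb_2\,d\zb_1-\zb_1\,d\zb_2}{|z|^4},\qquad b=\omega(\Lb)\in C^{\infty}(b\D).\]
A computation gives
\begin{equation}\label{EqnKoszul}
\dbar\frac{\zb_1}{|z|^2}=z_2\,\omega,\qquad\dbar\frac{\zb_2}{|z|^2}=-z_1\,\omega.
\end{equation}
By the Bochner--Martinelli formula there is a constant $\kappa\neq0$ such that
\begin{equation}\label{EqnBM}
\int_{b\D}hb\mu=\kappa\,h(0)\quad\text{for }h\in H^{\infty}(\D).
\end{equation}
We will find $u\in L^{\infty}(b\D)$, continuous if $f\in A(\D)$, such that
\begin{equation}\label{EqnMain}
\Lb u=fb.
\end{equation}
This suffices. Indeed, by \eqref{EqnKoszul} and \eqref{EqnMain} the functions
\[g_1=\frac{\zb_1f}{|z|^2}-z_2u,\qquad g_2=\frac{\zb_2f}{|z|^2}+z_1u\]
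are CR, and $z_1g_1+z_2g_2=f$ on $b\D$. By Lemma \ref{LemKnown}(c) they extend to elements of $\B$, and the
identity persists in $\D$.

First we modify $b$. By Lemma \ref{LemDensity} and \eqref{EqnBM} there is $a\in C^7(b\D)$ such that
\[\int_{b\D}h(b-\lambda^{10}a)\mu=0\quad\text{for all }h\in A^{\infty}(\D).\]
Lemma \ref{LemKnown}(b) gives $u_0\in W^7(b\D)\subset C^1(b\D)$ with $\Lb u_0=b-\lambda^{10}a$. Since $f$ is
CR,
\begin{equation}\label{EqnStep1}
\Lb(fu_0)=fb-\lambda^{10}af.
\end{equation}

Next we construct $u_1\in C(b\D)$ such that
\begin{equation}\label{EqnStep2}
\Lb u_1-\lambda^{10}af\in C^2(b\D).
\end{equation}
This condition is linear in $(u_1,a)$. By a partition of unity we may assume, for this step only, that $a$
has compact support in one of the balls $U$ of Lemma \ref{LemPrimitive}. By part (ii) of that lemma,
$f_1,\ldots,f_5$ are continuous on $U\cap\Dc$ and $f_5$ is of class $C^2$ there. By part (iv) and
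\eqref{EqnGamma},
\begin{equation}\label{EqnRecursion}
\Lb f_j=-j\rho_2^{-2}\lambda f_{j-1}+R_j\quad\text{on }U\cap\D,\qquad R_j\in C^{\infty}(U\cap\Dc).
\end{equation}
The field $\Lb$ is tangent to the surfaces $\{\rho=-\ep\}$, and $f$ converges boundedly along almost every
normal. We integrate \eqref{EqnRecursion} against a test function on these surfaces, integrate by parts, and
let $\ep\to0$. This shows that \eqref{EqnRecursion} also holds on $U\cap b\D$.

Put $c_0=\lambda^{10}a$. Let $1\leq j\leq5$, and suppose that $c_{j-1}=\lambda^{12-2j}d_{j-1}$ with
$d_{j-1}\in C^{8-j}$ supported in the support of $a$. Define
\[a_j=-\frac1j\,\rho_2^2\lambda^{11-2j}d_{j-1},\qquad c_j=-\Lb a_j.\]
Then $c_j=\lambda^{10-2j}d_j$ with $d_j\in C^{7-j}$, so the recursion can be continued. All $a_j$ and $c_j$
are of class $C^2$, and \eqref{EqnRecursion} gives
\[\Lb(a_jf_j)=c_{j-1}f_{j-1}-c_jf_j+a_jR_j.\]
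Thus $u_1=\sum_{j=1}^5a_jf_j$, extended by zero, is continuous and satisfies
\[\Lb u_1-\lambda^{10}af=-c_5f_5+\sum_{j=1}^5a_jR_j\in C^2(b\D).\]
This proves \eqref{EqnStep2}.

By \eqref{EqnStep1} and \eqref{EqnStep2}, the function $E=fb-\Lb(fu_0+u_1)$ belongs to $C^2(b\D)$. For
$h\in A^{\infty}(\D)$ we have $\Lb h=0$, so \eqref{EqnBM} gives
\[\int_{b\D}hE\mu=\int_{b\D}hfb\mu=\kappa\,h(0)f(0)=0.\]
By Lemma \ref{LemKnown}(b) there is $u_2\in W^2(b\D)$ with $\Lb u_2=E$. Since $b\D$ has real dimension three,
$u_2$ is continuous. Therefore $u=fu_0+u_1+u_2$ is a bounded solution of \eqref{EqnMain}, and it is
continuous when $f$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
Let $\mathcal I=z_1\B+\cdots+z_n\B$. We first show that every $f\in\B$ is congruent modulo $\mathcal I$ to a
holomorphic function in $C^{2n}(\Dc)$.

Let $q\in b\D$. Choose $j$ with $q_j\neq0$ and a neighborhood $V\subset U$ of $q$ on which the linear function
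$z_j$ has no zeros. Let $a_{\alpha}$ and $V'$ be as in Lemma \ref{LemCutoff}. Given $f\in\B$ and an integer
$m\geq0$, put $k=2(m+n+1)+1$ and
\[Tf=\sum_{|\alpha|\leq k}\frac{a_{\alpha}f_{\alpha}}{\alpha!},\]
extended by zero to $\D$. By Lemma \ref{LemPrimitive}(ii), $Tf$ is bounded, and it is continuous on $\Dc$ if $f$
is. By Lemma \ref{LemPrimitive}(iv) the sum for $\dbar Tf$ telescopes. Modulo forms that are smooth on $\Dc$, we
get
\[\dbar Tf\equiv\sum_{|\alpha|=k}\sum_i\frac{a_{\alpha+1_i}f_{\alpha}}{\alpha!}\dbar\gamma_i
+\sum_{|\alpha|\leq k}\frac{f_{\alpha}E_{\alpha}}{\alpha!}.\]
The first sum is in $C^{m+n+1}(\Dc)$ by Lemma \ref{LemPrimitive}(ii). The second is smooth on $\Dc$ by Lemma
\ref{LemPrimitive}(i) and Lemma \ref{LemCutoff}. So Lemma \ref{LemKnown}(a) provides
$v\in W^{m+n+1}(\D)\subset C^m(\Dc)$ with $\dbar v=\dbar(Tf/z_j)$. Then $g=Tf/z_j-v$ belongs to $\B$, and $f$ is
congruent modulo $\mathcal I$ to
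\[f-z_jg=f-Tf+z_jv.\]
This function is $C^m$ up to the boundary near every point of $V'\cap b\D$, because $Tf=f$ on $V'\cap\D$. By Lemma
\ref{LemPrimitive}(iii) it is also $C^m$ up to the boundary near every point where $f$ is $C^{m+1}$ up to the
boundary.

The sets $V'$ do not depend on $f$ or $m$. Cover $b\D$ by finitely many of them, say $V_1',\ldots,V_l'$. Apply the
construction $l$ times in succession, using $V_i'$ and $m=2n+l-i$ at the $i$th step. The function obtained after $i$
steps is $C^{2n+l-i}$ up to the boundary near each boundary point in $V_1'\cup\cdots\cup V_i'$. After $l$ steps we
have a holomorphic function $h\in C^{2n}(\Dc)$ with $f-h\in\mathcal I$.

Now let $f(0)=0$, so that $h(0)=0$. The standard Koszul complex argument shows that $h\in\mathcal I$; we give it in
order to count derivatives. Consider forms with values in the exterior algebra of $\C^n$. Let $\iota$ be contraction
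with $(z_1,\ldots,z_n)$, and let $e$ be exterior multiplication by $\zb/|z|^2$. Both act on the values only, so
$\iota\dbar=\dbar\iota$, $\iota^2=0$, and $\iota e+e\iota=1$ off the origin. Patching a local holomorphic solution
with $eh$, we get a $\C^n$-valued function $u_0\in C^{2n}(\Dc)$ that is holomorphic near $0$ and satisfies
$\iota u_0=h$.

For $1\leq i\leq n$ let $u_i=e\dbar u_{i-1}$. These forms vanish near $0$, are of class $C^{2n-i}$ on $\Dc$, and
satisfy $\iota u_i=\dbar u_{i-1}$. Also $u_n=0$, since it takes values in $\Lambda^{n+1}\C^n$. Put $v_n=0$. For
$i=n-1,\ldots,1$ the form $u_i-\iota v_{i+1}$ is $\dbar$-closed, and Lemma \ref{LemKnown}(a) gives $v_i$ with
coefficients in $W^{n+1}(\D)\subset C(\Dc)$ such that
\[\dbar v_i=u_i-\iota v_{i+1}.\]
The components of $u_0-\iota v_1$ then belong to $A(\D)$, and $\iota(u_0-\iota v_1)=h$. Hence $h\in\mathcal I$, and so
$f\in\mathcal I$.
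\end{proof}

\end{document}
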